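# No logarithmic gain in estimating optimal transport costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d\ge3$, the minimax risk of estimating $W_1(\mu,\nu)$ on $[0,1]^d$ from $n$ samples has been known since 2019 to lie between $(n\log n)^{-1/d}$ and $n^{-1/d}$. We prove that it is of order $n^{-1/d}$. More generally, the transport cost for $|x-y|^p$ has minimax rate $n^{-\min(p,2)/d}$ whenever $d\geq 3$ and $d>2\min(p,2)$. The empirical plug-in estimator is therefore rate optimal. For Hölder densities and $p\le1$, we show that no estimator improves on the smoothed plug-in rate by any iterated logarithm. The proof embeds a recursive secret-sharing scheme in a Euclidean transport problem.

## 1. Introduction

For $p>0$ and probability measures $\mu,\nu$ on $[0,1]^d$, put
$$\mathrm{OT}_p(\mu,\nu)=\min_{\pi}\int|x-y|^p\,d\pi(x,y),\qquad \alpha=\min(p,2),$$
where $\pi$ ranges over couplings. For $p\ge1$ this is $W_p^p$. For $p\le1$ it is the Hölder integral probability metric $\|\mu-\nu\|_*$, where
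$$\|\omega\|_*=\sup\Big\{\int f\,d\omega:\ |f(x)-f(y)|\le|x-y|^p\Big\}.$$
Given $n$ independent samples from each measure, let
$$\mathcal R_n=\inf_{\hat T}\sup_{\mu,\nu}\mathbb E\,|\hat T-\mathrm{OT}_p(\mu,\nu)|.$$
Liang [1] asked whether estimating such a distance is easier than estimating the measures under it.

### Previous results

For $p\ge1$ and $d>2p$, the best known bounds are
$$(n\log n)^{-\alpha/d}\lesssim\mathcal R_n\lesssim n^{-\alpha/d}.$$
The lower bound is due to Niles-Weed and Rigollet [2] for $p=1$ and to Manole and Niles-Weed [3] for more general costs. The same gap appears in the November 2026 results of Kato and Wang [4] for separated measures.

The empirical plug-in estimator attains the upper bound whenever $d>2\alpha$. For $p\le1$ this follows from the triangle inequality and [5]. For $p=2$ it is due to Chizat et al. [6], and for other $p$ see [3, 7].

For $\beta$-smooth densities and $p\le1$, a wavelet plug-in estimator attains $n^{-(\beta+p)/(2\beta+d)}$. Liang [1] proved a lower bound that is smaller by the factor $\log\log n/\log n$. It concerns the wavelet version of the metric, and an earlier version of that paper states it for $W_1$.

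A logarithmic gain was plausible. For total variation distance on a large alphabet, the best estimator with $n$ samples performs like the plug-in estimator with $n\log n$ samples [8, 9], and the lower bound in [2] is a reduction from that problem. We show that transport costs admit no such gain.

### New results

**Theorem 1.** Let $d\ge3$ and $p>0$. There is $c_0=c_0(d,p)>0$ such that, for all large $n$, some probability measure $\mu$ on $[0,1]^d$ satisfies
$$\inf_{\hat T}\sup_\nu\ \nu^{\otimes n}\Big(|\hat T-\mathrm{OT}_p(\mu,\nu)|\ge c_0\,n^{-\alpha/d}\Big)\ge\frac13 .$$
The estimator may depend on $\mu$. Consequently, if also $d>2\alpha$, then
$$\mathcal R_n\asymp n^{-\alpha/d}.$$

In particular, the minimax rate is $n^{-1/d}$ for $W_1$ when $d\ge3$, and $n^{-2/d}$ for $W_2^2$ when $d\ge5$. Estimating $W_1$ is thus as hard as estimating a measure under $W_1$, up to a constant.

The construction also removes the logarithmic gap in [4, Theorem 3.1] in the following range.

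**Corollary 2.** Let $p\ge1$, $d>2p$ and $\varepsilon_0>0$. Uniformly for $n^{-1/d+\varepsilon_0}\le\delta\le1/4$, the minimax risk of estimating $W_p$ over pairs with $W_p(\mu,\nu)\ge\delta$ is of order $\delta^{1-\alpha}n^{-\alpha/d}$.

Let $\log^*n$ be the number of times the logarithm must be applied to bring $n$ below $1$.

**Theorem 3.** Let $d\ge3$, $0<p\le1$ and $\beta\ge0$. Let $\mu$ be uniform on $[0,1]^d$, and let $\nu$ range over probability densities $g$ with $\|g-1\|_{C^\beta}\le1/2$. There is $C=C(d,p,\beta)$ such that, for all large $n$,
$$\inf_{\hat T}\sup_\nu\mathbb E\,|\hat T-\mathrm{OT}_p(\mu,\nu)|\ \ge\ e^{-C(\log^*n)^2}\;n^{-\frac{\beta+p}{2\beta+d}} .$$

The factor $e^{C(\log^*n)^2}$ grows more slowly than every fixed iterate of the logarithm. We do not know whether it can be removed. We also do not determine the exact rate for $W_p$ itself when $p>1$ and no separation is assumed. The constants in our lower bounds are extremely small.

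### Idea of the proof

We build a hierarchical flow network with about $n$ leaves. The root holds a secret. Each block distributes its own secret among its children by a secret-sharing scheme, and the leaves' secrets determine the supplies in the network. A sample sees only a small constant fraction of the leaves, so it reveals almost nothing about the root.

The minimum cost of a flow nevertheless decodes the root's secret. Lemma 4 shows that a network can decode any code, losing only a small fraction of the signal if the code has large distance. We make these losses summable over the levels. We then draw the network in $\mathbb R^d$ and convert it to a transport problem, with bounded total overhead in volume and in mass.

The ingredients we borrow are Shamir's secret sharing [10], the averaging of gradients in the lifting theorem of Godefroy and Kalton [11], the classical reduction of capacitated flows to transportation problems [12], and Le Cam's method with two mixtures.

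**Conventions.** Implicit constants depend only on $d,p,\beta$. A *charge* on a finite set is a real function with sum zero. An arc $e$ has tail $e^-$, head $e^+$ and a real cost $D_e$. A *flow* is a function $F\ge0$ on arcs. Its cost is $\sum_eD_eF_e$, and its divergence is outflow minus inflow. A potential $\phi$ on the vertices is *feasible* if $\phi(e^-)-\phi(e^+)\le D_e$ for every arc.

## 2. Decoding by a flow

A *code* with secret alphabet $A$ and share alphabet $A'$ is a finite set $\mathcal C$ with a surjection $\chi_0:\mathcal C\to A$ and maps $\chi_1,\dots,\chi_M:\mathcal C\to A'$. We call $\chi_0(c)$ the secret of $c$, and $\chi_1(c),\dots,\chi_M(c)$ its shares. The code has *overlap* $\epsilon$ if codewords with different secrets agree in at most $\epsilon M$ shares. We use three codes.

* **Inclusion.** Here $\mathcal C=A\subseteq A'$ and the single share is the secret. Thus $M=1$ and $\epsilon=0$.
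* **Hadamard.** Here $\mathcal C=A=\mathbb F_2^k$ and $A'=\mathbb F_2$. The shares are the values of all $M=2^k$ linear forms, and $\epsilon=1/2$.
* **Polynomial.** Here $A'=\mathbb F_q$ with $q\ge16$, and $A$ is identified with a subset of $\mathbb F_q^2$. Codewords are the polynomials of degree at most $8$ whose coefficients of degrees $7$ and $8$ form an element of $A$. That element is the secret. The shares are the $M=q$ values of the polynomial, so $\epsilon=8/q$. For a uniform codeword with a given secret, any seven shares are independent and uniform.

Given $A$, a length $U>0$ and an integer $R\ge2$, define a grid and charges on it:
$$X=\Big\{0,\tfrac{U}{R-1},\tfrac{2U}{R-1},\dots,U\Big\}^A,\qquad 
\tau_a=\frac{\mathrm{Unif}\{x\in X:x_a=U\}-\mathrm{Unif}\{x\in X:x_a=0\}}{U}.\tag{1}$$
Note that $\sum_xx_a\tau_a(x)=1$. Define $X'$ and $\tau'_b$ in the same way from $A',U',R'$.

Let $G=(X')^M\times X$, and identify $X$ with $\{0\}\times X\subset G$. For $z=(x^1,\dots,x^M,y)$ and $c\in\mathcal C$, put
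$$\phi_c(z)=\sum_{i=1}^Mx^i_{\chi_i(c)}+y_{\chi_0(c)},\qquad D(z,z')=\max_{c\in\mathcal C}\big(\phi_c(z)-\phi_c(z')\big).$$

A *fibre of type $i$* is a copy of $X'$ in $G$, obtained by varying $x^i$ and fixing the other components. Place the charge $\tau'_{\chi_i(c)}$ on each fibre of type $i$. Let $\sigma_c$ be the average of these charges over all fibres of all types.

**Lemma 4.** Let $c$ have secret $a$, and put $T=U/U'$. On the complete directed graph on $G$ with costs $D$, there is a flow with divergence $\sigma_c-(1-\epsilon)\tau_a$, total size $\sum_eF_e\le1/U'+1/U$, and cost at most $\epsilon+\zeta$, where
$$\zeta=2\Big(\frac M{R'}+\frac TR+\frac MT+\frac1R\Big).$$

*Proof.* The cost $D$ satisfies the triangle inequality and vanishes on the diagonal. Hence some optimal flow goes directly from the positive part of the divergence to its negative part. This gives the bound on total size. By linear programming duality, it remains to show that every feasible potential $f$ satisfies
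$$\langle f,\sigma_c\rangle-(1-\epsilon)\langle f,\tau_a\rangle\le\epsilon+\zeta .$$

Extend $f$ to the solid box $([0,U']^{A'})^M\times[0,U]^A$ by
$$f(z)=\min_{z'\in G}\big(f(z')+D(z,z')\big).$$
The extension satisfies $f(z)-f(z')\le D(z,z')$. It is continuous and piecewise affine, and each piece has some $\phi_{c'}$, $c'\in\mathcal C$, as its linear part. At a uniformly random point of the box, $\nabla f$ therefore equals $\nabla\phi_{c^*}$ for a random codeword $c^*$.

For a coordinate of the box, consider the mean of $f$ on the top face minus its mean on the bottom face, divided by the side length. This quotient equals the mean partial derivative. It is $\mathbb P(\chi_i(c^*)=b)$ for the coordinate $x^i_b$, and $\mathbb P(\chi_0(c^*)=a)$ for the coordinate $y_a$.

Now pass to the grid. Divide $[0,U]$ into $R$ equal intervals. The $k$th interval contains the $k$th grid point, so a uniform variable can be rounded to a uniform grid point with error at most $U/R$. Rounding all coordinates changes $f$ by at most $MU'/R'+U/R$. Therefore
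$$\langle f,\sigma_c\rangle\le\frac1M\sum_{i=1}^M\mathbb P\big(\chi_i(c^*)=\chi_i(c)\big)+\frac{2M}{R'}+\frac{2T}R .$$
Rounding $y$ and setting every $x^i$ to zero changes $f$ by at most $MU'+U/R$. Therefore
$$\langle f,\tau_a\rangle\ge\mathbb P(\chi_0(c^*)=a)-\frac{2M}T-\frac2R .$$
Finally, the overlap condition gives
$$\frac1M\sum_{i=1}^M\mathbb P\big(\chi_i(c^*)=\chi_i(c)\big)\le\epsilon+(1-\epsilon)\,\mathbb P(\chi_0(c^*)=a).$$
Combining the three inequalities proves the lemma. ∎

## 3. The hierarchical network

### 3.1 Schedules

Fix $\xi=p/(4(d+p))$. A *schedule* consists of:

* integers $K\ge4d+2$ and $J\ge1$;
* alphabets $A_0,\dots,A_J$, each of size at least two;
* for $1\le j\le J$, one of the three codes, with secrets in $A_j$, with $M_j$ shares in $A_{j-1}$, and with overlap $\epsilon_j$;
* numbers $T_1,\dots,T_J$.

Put $T_0=1$ and, with empty products equal to $1$,
$$L_j=2^{j+K},\qquad \Pi_j=L_1\cdots L_j,\qquad \Lambda_j=\Pi_j^d,\qquad U_j=T_1\cdots T_j,$$
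$$\eta_j=\prod_{1\le i\le j}(1-\epsilon_i),\qquad \eta=\eta_J,\qquad t_j=2^{10}j^4/\eta .$$
Let $R_j$ be the least power of two with $R_j\ge t_{j+1}T_j$. Define $X_j$ and $\tau_{j,a}$ by (1) from $A_j,U_j,R_j$. Let $I(j)$ be the number of polynomial codes among the first $j$ levels.

We require the following for $1\le j\le J$.

* **(S1)** $M_j$ is a power of two, $M_j\le32j^2$, and $t_j\le T_j\le L_j^{p(1-\xi)}$.
* **(S2)** $|X_0|\le L_0^d$ and $M_j|X_{j-1}|^{M_j-1}|X_j|\le L_j^d$.
* **(S3)** $8^{I(j-1)}\gtrsim j^3$.

Sections 6 and 7 each exhibit such a schedule. In Sections 3–5, implicit constants do not depend on $K$ or $J$.

At level $j$ we apply Section 2 with $X'=X_{j-1}$ and $X=X_j$, and write $G_j,\zeta_j$ for $G,\zeta$. By (S1), we have $0\le\phi_c\le2U_j$ on $G_j$, so $|D|\le2U_j$. Also $\zeta_j\le8M_j/t_j\le\eta/(4j^2)$, whence
$$\sum_j\zeta_j\le\eta/2.\tag{2}$$
The second quantity bounded in (S2) is the number of fibres of $G_j$. It is a power of two, so it divides $L_j^d$. Moreover $|G_j|\le L_{j-1}^dL_j^d<L_j^{2d}$.

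Define lengths by $s_0=s_1=1$, $\ell_0=|X_0|+1$ and, for $j\ge1$,
$$s_{j+1}=2^{-(4d+2)}L_js_j,\qquad w_j=L_j^{4d}s_{j+1},\qquad \ell_j=L_j(w_j+\ell_{j-1}).$$
By induction, $s_j$ divides $s_{j+1}$, $w_j$ and $\ell_{j-1}$. We have $s_{j+1}=2^{-(4d+2)j}\Pi_j$, and so
$$\frac{\ell_j}{\Pi_j}-\frac{\ell_{j-1}}{\Pi_{j-1}}=\frac{w_j}{\Pi_{j-1}}=2^{(4d+1)K-j}.$$
Therefore
$$\Pi_j\le\ell_j\le2^{O(K)}\Pi_j,\qquad 2^{-O(j+K)}\Pi_j\le s_j\le\Pi_j.\tag{3}$$

### 3.2 Blocks

A *level-$j$ block* is a directed graph drawn in a translate of $[0,\ell_j]^d$. It has distinguished vertices, called *terminals*, indexed by $X_j$. Relative to the corner of the cube, the $k$th terminal is at
$$(0,ks_{j+1},\dots,ks_{j+1}),\qquad 1\le k\le|X_j|.$$
A level-$0$ block, or *leaf*, consists of its terminals and has no arcs.

For $j\ge1$, divide $[0,\ell_j]^d$ into $L_j^d$ cells of side $w_j+\ell_{j-1}$. In each cell, using coordinates relative to its corner, put a level-$(j-1)$ block in $[w_j,w_j+\ell_{j-1}]^d$. These blocks are the *children*. A level-$j$ block thus contains $\Lambda_j$ leaves.

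Assign equally many children to each fibre of $G_j$. A fibre is a copy of $X_{j-1}$, so this assigns the terminals of each child to distinct points of $G_j$.

Number the points of $G_j$, starting with those of $X_j$. Continue the numbering through the ordered pairs of distinct points. Give item number $k$ the offset $o_k=ks_{j+1}$. Since $k\le|G_j|^2<L_j^{4d}$, we have $0<o_k<w_j$.

**Nets.** The *net* of a point $k$ of $G_j$ contains, in every cell, the $d$ axis-parallel segments crossing the cell through $(o_k,\dots,o_k)$. Suppose the child in that cell has a terminal assigned to $k$, located at $(w_j,u_k,\dots,u_k)$. Then the net also contains the path from this terminal that changes coordinates $1,2,\dots,d$ to $o_k$, one after another.

Each net is connected. For $k\le|X_j|$, net $k$ contains the $k$th terminal of the new block.

Different nets are disjoint. Indeed, within a cell, every point of net $k$ has at least $d-1$ coordinates in $\{o_k,u_k\}$, where $u_k$ is omitted if undefined. These sets are disjoint for different $k$, because the $u_k$ are distinct and exceed $w_j$. A common point would thus require $2(d-1)\le d$, which fails for $d\ge3$.

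**Links.** Suppose item $m$ is the ordered pair $(k,k')$. Its *link* is the path in the first cell from $(o_m,o_k,\dots,o_k)$ to $(o_m,o_{k'},\dots,o_{k'})$ that changes coordinates $2,\dots,d$ one after another. It joins net $k$ to net $k'$.

Different links have different first coordinates, so they are disjoint. A link can meet a net only where its coordinates $2,\dots,d$ are all equal. This happens only at its endpoints.

Nets and links meet a child's cube only at that child's terminals, and they arrive perpendicularly to the face.

**Arcs.** Subdivide nets and links into edges of the lattice $s_j\mathbb Z^d$. Replace each net edge by two opposite arcs of cost zero. Direct each link from $k$ to $k'$, give its first arc cost $D(k,k')$, and give its other arcs cost zero. These are the *level-$j$ arcs*. Each has capacity
$$\kappa_j=3\Lambda_j/U_{j-1}.$$
Let $m_j$ be their total capacity in one level-$j$ block. By (3) and $T_j\le L_j^p$,
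$$m_j\le2d(\ell_j/s_j+1)^d\kappa_j\le2^{O(j+K)}\Lambda_j/U_j.\tag{4}$$

### 3.3 Labellings

A *labelling* of a level-$j$ block with *state* $a\in A_j$ is defined recursively. If $j\ge1$, choose a codeword $c$ with secret $a$, and choose for each child assigned to a fibre of type $i$ a labelling with state $\chi_i(c)$. A leaf with state $b$ carries the charge $\tau_{0,b}$ on its terminals. Let $\sigma$ be the sum of all leaf charges. The graph, costs and capacities do not depend on the labelling.

**Lemma 5.** For every labelling of a level-$j$ block with state $a$, the following hold.

**(P)** There is a feasible potential $\phi$ with values in $[0,3U_j]$ such that $\phi(x)=x_a$ at each terminal $x\in X_j$ and $\langle\phi,\sigma\rangle=\Lambda_j$. Its oscillation on each level-$i$ sub-block is at most $3U_i$.

**(F)** There is a flow within the capacities that has divergence $\sigma-\eta_j\Lambda_j\tau_{j,a}$ and cost at most $\big(1-\eta_j+\sum_{i\le j}\zeta_i\big)\Lambda_j$.

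*Proof.* For a leaf, take $\phi(x)=x_a$ and the zero flow. Let $j\ge1$, and let $c$ be the block's codeword.

For (P), give net $k$ the value $\phi_c(k)$. Give the interior vertices of a link the value of the net at its head. On a fibre of type $i$, the function $\phi_c$ equals $x_{\chi_i(c)}$ plus a constant in $[0,2U_j]$. Add this constant to the inductively given potential of each child assigned to that fibre.

The definitions agree at the children's terminals, and all arc constraints hold by the definition of $D$. The values lie in $[0,2U_j+3U_{j-1}]\subset[0,3U_j]$. Each leaf contributes $1$ to $\langle\phi,\sigma\rangle$.

For (F), start with the children's flows. It remains to realize, on level-$j$ arcs, the divergence
$$\eta_{j-1}\Lambda_{j-1}\sum_{\text{children}}\tau_{j-1,\,\text{state of child}}-\eta_j\Lambda_j\tau_{j,a}.$$
Summing this charge over each net gives the charge $\eta_{j-1}\Lambda_j\big(\sigma_c-(1-\epsilon_j)\tau_{j,a}\big)$ on $G_j$. Send $\eta_{j-1}\Lambda_j$ times the flow of Lemma 4 along the links. This costs at most $(\eta_{j-1}-\eta_j+\zeta_j)\Lambda_j$.

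Each net is now balanced, so its remaining charge can be routed along a spanning tree at no cost. The flow on any level-$j$ arc is at most the positive mass of the displayed charge plus the total flow sent through links. This is at most
$$2\Lambda_j(1/U_{j-1}+1/U_j)\le\kappa_j-\Lambda_j/U_j.\tag{5}$$
∎

Fix distinct $a_0,a_1\in A_J$. A *tile* is a level-$J$ block with one change: for distinct $x,x'\in X_J$, the cost of the link from $x$ to $x'$ is lowered from $\max_a(x_a-x'_a)$ to $x_{a_1}-x'_{a_1}$.

If the tile has state $a_1$, the potential in (P) remains feasible.

If it has state $a_0$, the charge $\eta\Lambda_J\tau_{J,a_0}$ can be routed at no cost, using links between points that differ only in coordinate $a_0$. By (5) there is enough spare capacity. Adding this flow to (F) and using (2), we obtain:

**(F′)** A tile with state $a_0$ has a flow within the capacities with divergence $\sigma$ and cost at most $(1-\eta/2)\Lambda_J$.

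## 4. From flows to Euclidean transport

Put $\rho=2^{1/p}\ell_J$. For an integer $N\ge1$, divide $[0,3\rho N]^d$ into cubes of side $3\rho$, and centre a tile in each. Let $\Lambda=N^d\Lambda_J$ be the number of leaves, and put $h=1/(3\rho N)$. By (3),
$$2^{-O(K)}\le\Lambda h^d\le1.\tag{6}$$
Hypothesis $H_0$ is that every tile has state $a_0$. Hypothesis $H_1$ is that every tile has state $a_1$. From now on, $\sigma$ denotes the total charge of all tiles.

For $1\le j\le J$, set $\gamma_j=L_j^{-2}/9$ and
$$g_j=(s_j/2)^p\min\big\{(1+2\gamma_j)^p-(1+\gamma_j)^p,\ (1+\gamma_j)^p-(1-\gamma_j)^p\big\}.$$
Then $2^{-O(j+K)}\Pi_j^p\le g_j\le s_j^p$. Since $U_j\le\Pi_j^{p(1-\xi)}$ and $\Pi_j\ge2^{j^2/2}$,
$$\theta:=\min_{1\le j\le J}\frac{g_j}{3U_j}\ge2^{-O(K)}.\tag{7}$$

Let $e$ be a level-$j$ arc. Since $|\theta D_e|\le g_j$, the intermediate value theorem gives a point $z_e$ on $e$, within $\gamma_js_j/2$ of its midpoint, such that
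$$|z_e-e^+|^p-|z_e-e^-|^p=\theta D_e.\tag{8}$$
Writing $\kappa_e$ for the capacity of $e$, define
$$\mu_*=\sum_e\kappa_e\delta_{z_e},\qquad \nu_\sigma=\sum_e\kappa_e\delta_{e^-}-\sigma,\qquad B=\sum_e\kappa_e|z_e-e^-|^p.$$
Each leaf terminal is the tail of exactly one arc, of capacity $\kappa_1\ge1$, and $|\sigma|\le1$. So $\nu_\sigma$ is a nonnegative measure with the same mass as $\mu_*$. Neither $\mu_*$ nor $B$ depends on the labelling.

**Lemma 6.** Under $H_0$, some coupling $\pi$ of $\mu_*$ and $\nu_\sigma$ is supported on $\{|x-y|\le\rho\}$ and satisfies
$$\int|x-y|^p\,d\pi\le B+\theta\Lambda(1-\eta/2).$$
Under $H_1$, every coupling satisfies
$$\int\min(|x-y|,\rho)^p\,d\pi\ge B+\theta\Lambda.$$

*Proof.* Under $H_0$, take the flow $F$ from (F′) in every tile. From $z_e$, send mass $F_e$ to $e^+$ and mass $\kappa_e-F_e$ to $e^-$. The second marginal is $\nu_\sigma$. By (8), the cost is $B+\theta\sum_eD_eF_e$.

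Under $H_1$, take the potential $\phi$ from (P) in every tile. We claim that, for every arc $e$ and vertex $v$,
$$|z_e-e^-|^p+\theta\big(\phi(e^-)-\phi(v)\big)\le\min(|z_e-v|,\rho)^p.\tag{9}$$
Regard the atoms of $\mu_*$ as indexed by arcs. Against any coupling, the left side integrates to $B+\theta\langle\phi,\sigma\rangle=B+\theta\Lambda$. So (9) proves the lemma.

The left side of (9) is at most $s_J^p+3\theta U_J\le2s_J^p\le\rho^p$. This handles the truncation, and also every $v$ in another tile. If $v$ is an endpoint of $e$, then (9) follows from (8) and feasibility.

Otherwise, let $e$ have level $j$. Let $i\ge j$ be the level of the smallest block containing both $e$ and $v$. Since $\theta(\phi(e^-)-\phi(v))\le3\theta U_i\le g_i$, it suffices to show
$$|z_e-e^-|\le\tfrac{s_i}2(1+\gamma_i),\qquad |z_e-v|\ge\tfrac{s_i}2(1+2\gamma_i).\tag{10}$$

*Case $i>j$.* The arc $e$ lies in the cube $Q$ of a child of the level-$i$ block. The corners of $Q$ lie on that block's lattice of spacing $s_i$. The vertex $v$ is either a point of this lattice outside $Q$, or lies in another child's cube. Hence $|z_e-v|\ge s_i$. Also $|z_e-e^-|\le s_j\le s_i/2$. This gives (10).

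*Case $i=j$.* The first inequality in (10) holds by the choice of $z_e$. For the second, let $\bar z$ be the midpoint of $e$. We check that
$$|\bar z-v|^2\ge s_j^2/4+s_j^2/L_j^2.\tag{11}$$

* If $v$ is on the lattice of spacing $s_j$, then $|\bar z-v|\ge s_j$, since $v$ is not an endpoint of $e$.
* If $v$ is in a child's cube that does not meet $e$, then again $|\bar z-v|\ge s_j$.
* If $v$ is in a child's cube that meets $e$, then $e$ meets it perpendicularly at a terminal $x$. Hence $|\bar z-v|^2\ge s_j^2/4+|x-v|^2$. Now $v\ne x$ is either on the child's lattice of spacing $s_{j-1}$, or in a grandchild, at distance at least $w_{j-1}$ from $x$. Thus $|x-v|\ge s_{j-1}\ge s_j/L_j$.

This proves (11), which implies $|\bar z-v|\ge\frac{s_j}2(1+3\gamma_j)$. Since $|z_e-\bar z|\le\gamma_js_j/2$, we obtain (10). ∎

## 5. The state is hidden

Choose the labelling at random from the top down. Given its state, each non-leaf block independently chooses a uniform codeword with that secret. Different tiles are labelled independently. This defines priors under $H_0$ and $H_1$.

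Suppose that, given the labelling, the leaves emit independent observations, with law $P_{0,a}$ for a leaf in state $a$. Let $P_{j,a}$ be the law of all observations from a randomly labelled level-$j$ block with state $a$. Put
$$\mathrm{tv}_j=\max_{a,a'}\mathrm{TV}(P_{j,a},P_{j,a'}).$$

**Lemma 7.** There is a constant $C_0$ such that $\mathrm{tv}_0\le2^{-C_0K}$ implies $\mathrm{tv}_J\le2^{-8^{I(J)}}$.

*Proof.* Put $x=L_j^d\,\mathrm{tv}_{j-1}$. Given the block's codeword, the observations from its $L_j^d$ children are independent. Hence $\mathrm{tv}_j\le x$ for every code.

For a polynomial code we claim that $\mathrm{tv}_j\le x^8$. We may assume $x\le1$. Write $M=M_j$ and
$$Q_b=P_{j-1,b}^{\otimes L_j^d/M},\qquad \Delta_b=Q_b-Q_0\qquad(b\in\mathbb F_q).$$
Then $\|\Delta_b\|_1\le2x/M$. Grouping the children by type gives
$$P_{j,a}=\mathbb E\Big[\bigotimes_{i=1}^M\big(Q_0+\Delta_{\chi_i(c)}\big)\ \Big|\ \chi_0(c)=a\Big].$$
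Expand the product. Any seven shares are independent and uniform, so terms with at most seven factors $\Delta$ have expectations that do not depend on $a$. Hence
$$\mathrm{tv}_j\le\sum_{k\ge8}\binom Mk\Big(\frac{2x}M\Big)^k\le x^8\sum_{k\ge8}\frac{2^k}{k!}\le x^8 .$$

At every level, therefore,
$$8^{-I(j)}\log_2\mathrm{tv}_j\le8^{-I(j-1)}\big(\log_2\mathrm{tv}_{j-1}+d(j+K)\big).$$
Summing and using (S3) gives $8^{-I(J)}\log_2\mathrm{tv}_J\le\log_2\mathrm{tv}_0+O(K)$. This is at most $-1$ when $C_0$ is large. ∎

We use the following standard form of **Le Cam's argument**. Suppose a functional of $\nu$ is at most $V$ on the support of one prior, and at least $V+\Delta$ on the support of another. Suppose also that the two mixture laws of a Poisson process with intensity $2n\nu$ are at total variation distance $o(1)$. Then every estimator based on $n$ samples errs by at least $\Delta/2$ with probability at least $1/2-o(1)$, for some $\nu$.

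Indeed, the process has at least $n$ points with probability $1-o(1)$, and $n$ of them chosen at random form an i.i.d. sample from $\nu$. Thresholding the estimator at $V+\Delta/2$ gives a test between the mixtures, and its two error probabilities sum to at least $1-o(1)$.

## 6. Proofs of Theorem 1 and Corollary 2

### The schedule

For $i\ge0$, let $q_i$ be the least power of two with $q_i\ge64(i+1)^2$. Take $A_0=\mathbb F_{q_0}$, and $A_j=\mathbb F_{q_i}$ for $2^i\le j<2^{i+1}$. At levels $j=2,4,8,\dots$ use the polynomial code, which is possible because $q_i\le q_{i-1}^2$. At all other levels use the inclusion code. Take $T_j=t_j$. Then
$$\eta\ge1-\sum_{i\ge0}8/q_i\ge3/4 .$$

At $j=2^i$ with $i\geq1$, we have $M_j=q_{i-1}<128i^2\le32j^2$. The numbers $T_j$ and $R_j$ are bounded by a polynomial in $j$. The logarithm of the number of fibres is therefore $O(\log^5(j+2))$. So (S1) and (S2) hold for a constant $K=K(d,p)$ that does not depend on $J$. Also $8^{I(j-1)}\ge j^3/8$, which is (S3).

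Take $J=\lceil4(\log n)^{1/3}\rceil$. Then $2^{-8^{I(J)}}\le n^{-5}$, while $\Lambda_J$ and $\rho$ are $2^{O(J^2)}=n^{o(1)}$.

Take $N=\lceil(C_1n/\Lambda_J)^{1/d}\rceil$, with a constant $C_1$ chosen below. For large $n$ we have $C_1n\le\Lambda\le2^dC_1n$, and $h\asymp n^{-1/d}$ by (6).

### The measures

Let $m$ be the total mass of $\mu_*$. Since $U_j\ge j!$, (4) gives
$$\Lambda\le m=\sum_{j=1}^J\frac{\Lambda}{\Lambda_j}m_j\le\Lambda\sum_{j\ge1}\frac{2^{O(j)}}{j!}=O(\Lambda).$$
Obtain probability measures $\mu,\nu$ on $[0,1]^d$ from $\mu_*,\nu_\sigma$ by scaling space by $h$ and mass by $1/m$. By (7), the gap in Lemma 6 becomes
$$\Delta_n=\frac{h^p\theta\eta\Lambda}{2m}\gtrsim n^{-p/d}.$$
Put $\rho_n=h\rho=n^{-1/d+o(1)}$. Lemma 6 gives a number $V_n$ such that
$$\begin{aligned}
H_0:&\quad\text{some coupling is supported on }\{|x-y|\le\rho_n\}\text{ and has }\int|x-y|^p\,d\pi\le V_n;\\
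H_1:&\quad\text{every coupling has }\int\min(|x-y|,\rho_n)^p\,d\pi\ge V_n+\Delta_n.
\end{aligned}\tag{12}$$

### Indistinguishability

Observe a Poisson process with intensity $2n\nu$. Given the labelling, the counts at distinct vertices are independent. Only the counts at leaf terminals depend on the labelling.

At terminal $x$ of a leaf in state $a$, the mean count is $2n(\kappa_1-\tau_{0,a}(x))/m$. In every state, the leaf therefore receives no points except with probability at most $2|X_0|\kappa_1/C_1$. Choose $C_1$ so that this is at most $2^{-C_0K}$.

Then $\mathrm{tv}_0\le2^{-C_0K}$. By Lemma 7, the two mixtures are at total variation distance at most $N^dn^{-5}=o(1)$. Le Cam's argument and (12) prove Theorem 1 for $p\le2$.

### The case $p>2$

We translate one marginal, as in [3, 4]. Start from the measures $\mu,\nu$ constructed for exponent $2$. Let $n^{-1/d+\varepsilon_0}\le\delta\le1/4$, let $\mathbf e_1$ be the first basis vector, and put
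$$Sx=\tfrac12\big(x_1/\sqrt{p-1},\,x_2,\dots,x_d\big).$$
Let $\mu'$ be the image of $\mu$ under $x\mapsto Sx+2\delta\mathbf e_1$, and let $\nu'$ be the image of $\nu$ under $S$. Both are supported in $[0,1]^d$, and the two mixtures remain indistinguishable.

Now $\mathrm{OT}_p(\mu',\nu')$ is the optimal transport cost between $\mu$ and $\nu$ for the cost $\Phi(x-y)$, where $\Phi(u)=|2\delta\mathbf e_1+Su|^p$. Write
$$\Phi(u)=\Phi(0)+\partial_1\Phi(0)\,u_1+\Psi(u).$$
All terminals of a leaf have the same first coordinate, and each leaf charge sums to zero. So the integral of the affine part is the same for every coupling and every labelling. By the first line of (12), it equals $(2\delta)^p+O(\delta^{p-1}\rho_n)$.

The function $\Psi$ is convex and is minimized at $0$, so it is nondecreasing along rays from $0$. By the choice of $S$, Taylor's formula gives a constant $b_p>0$ with
$$\Psi(u)=b_p\delta^{p-2}|u|^2+O(\delta^{p-3}\rho_n^3)\qquad\text{for }|u|\le\rho_n.$$
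Hence, for all $u$,
$$\Psi(u)\ge b_p\delta^{p-2}\min(|u|,\rho_n)^2-O(\delta^{p-3}\rho_n^3).$$
Since $\rho_n^3/\delta=o(n^{-2/d})$, (12) shows that the values of $\mathrm{OT}_p(\mu',\nu')$ under the two hypotheses are separated by a gap $\gtrsim\delta^{p-2}n^{-2/d}$. Taking $\delta=1/4$ completes the proof of Theorem 1. ∎

### Proof of Corollary 2

The upper bound $\delta^{1-\alpha}n^{-\alpha/d}$ is contained in [4, Theorem 3.1]. For the lower bound when $p>2$, use the pair $\mu',\nu'$ above.

For $1\le p\le2$, shrink $\mu$ and $\nu$ into $[0,1/(2d)]^d$ and give them mass $1/2$. Add an atom of mass $1/2$ to each, at $(1,\dots,1)$ and at $(1-2\delta,1,\dots,1)$ respectively. The two clusters are balanced, and the distance between them exceeds both diameters. So an optimal coupling moves no mass between them, and the new cost is
$$\tfrac12(2\delta)^p+\tfrac12(2d)^{-p}\,\mathrm{OT}_p(\mu,\nu).$$
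By (12), $V_n+\Delta_n\le\rho_n^p=o(\delta^p)$.

In both cases all pairs have $W_p\ge\delta$. The hypotheses are separated by two thresholds for $W_p^p$, each of order $\delta^p$, whose difference is $\gtrsim\delta^{p-\alpha}n^{-\alpha/d}$. Their $p$th roots differ by $\gtrsim\delta^{1-\alpha}n^{-\alpha/d}$, and Le Cam's argument applies. ∎

## 7. Proof of Theorem 3

The heavy atoms at high levels must now be spread over large balls. This is harmless if $U_j$ is nearly as large as $\Pi_j^p$. We therefore take $T_j$ large at most levels and confine the coding to short bursts.

### The schedule

Fix a power of two $q_*\ge64$ with $q_*^3\ge8/\xi$. Let $\psi(x)$ be the least power of two that is at least $\max(q_*,4\log_2x)$. Start from $\psi(\log n)$ and iterate $\psi$ until reaching $q_*$. In increasing order, this gives powers of two
$$q_*=q_1<\dots<q_\lambda=\psi(\log n),\qquad \lambda=O(\log^*n),\qquad 8^{q_{i-1}}\ge q_i^{12}.$$

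For each $q=q_i$, the levels $q^4,\dots,q^4+q+2$ form a *burst*. Different bursts are disjoint. Let $J$ be the last level of the last burst. Take $A_j=\mathbb F_q$ for $q^4<j<q^4+q+2$, and $A_j=\mathbb F_2$ at all remaining levels.

Use the Hadamard code at level $q^4+1$ and polynomial codes at the next $q$ levels. Use inclusion codes everywhere else. Then
$$\eta=\prod_i\tfrac12(1-8/q_i)^{q_i}\ge2^{-17\lambda},\qquad \log t_j=O(\lambda+\log j).$$
Take $T_j=t_j$ in bursts and $T_j=L_j^{p(1-\xi)}$ elsewhere. Take $K=C_2\lambda^2$, with $C_2$ a large integer constant. Then (S1) holds, $|X_0|\le L_0^d$, and $\eta\ge2^{-K}$.

For the rest of (S2) there are two cases.

* If $M_j=1$, then $A_j=\mathbb F_2$. Since $p\le1$, the number of fibres is $R_j^2\le4t_{j+1}^2L_j^2\le L_j^3\le L_j^d$.
* If $M_j>1$, then $j-1$ and $j$ lie in a burst with $q\le j^{1/4}$. The binary logarithm of the number of fibres is $O(\sqrt j\,(\lambda+\log j))$. This is at most $j+K$ when $C_2$ is large.

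For (S3), suppose $j$ comes after burst $i-1$ and no later than the end of burst $i$. Then $j\le2q_i^4$, so
$$8^{I(j-1)}\ge8^{q_{i-1}}\ge q_i^{12}\ge j^3/8.$$
The remaining $j$, up to the end of the first burst, are bounded by a constant.

We also have $8^{I(J)}\ge(\log n)^{12}$ and $J=O((\log\log n)^4)$. In particular $\rho=n^{o(1)}$.

At most $4j^{1/4}$ of the first $j$ levels lie in bursts, and none do if $j<q_*^4$. So their number is at most $\xi j/2$. Since $\log_2\Pi_j\ge j(j+K)/2$, the product of $L_i$ over these levels is at most $\Pi_j^\xi$. Therefore
$$U_j\ge\Pi_j^{p(1-\xi)^2}\ge\Pi_j^{p(1-2\xi)}.\tag{13}$$

### Smoothing

Write $\mu_*-\nu_\sigma=\sum_{j=0}^J\omega_j$, where
$$\omega_0=\sigma,\qquad \omega_j=\sum_{e\text{ of level }j}\kappa_j(\delta_{z_e}-\delta_{e^-})\quad(j\ge1).$$
Put $m_0=1$. Each level-$j$ block then carries a part of $\omega_j$ of total variation at most $2m_j$.

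Fix a smooth probability density supported in the unit ball. Let $f_j$ be the convolution of $\omega_j$ with this density rescaled to radius
$$r_j=\big(2^{-C_3(j+K)}U_j\big)^{1/p},$$
and put $f=\sum_jf_j$. Only $f_0$ depends on the labelling. By (4) and (7), a large constant $C_3$ ensures that $r_j\le\Pi_j/4$ and
$$\|f-(\mu_*-\nu_\sigma)\|_*\le\sum_j2m_j\frac{\Lambda}{\Lambda_j}r_j^p\le\frac{\theta\eta\Lambda}8 .$$
By Lemma 6, the values of $\|f\|_*$ under $H_0$ and $H_1$ are separated by at least $\theta\eta\Lambda/4$. The function $f$ has integral zero and is supported in $[0,1/h]^d$.

A ball of radius $r_j$ meets $O(1)$ level-$j$ blocks. Derivatives of $f_j$ of order $k\le\beta+1$ are therefore $O(m_jr_j^{-d-k})$. Since $hr_j\le1$ and $U_j\ge1$, (4) and (13) give
$$\|h^\beta f_j(\cdot/h)\|_{C^\beta}\lesssim m_jr_j^{-d-\beta}\le2^{O(j+K)}\,\Pi_j^d\,U_j^{-(d+p)/p}\le2^{O(j+K)}\,\Pi_j^{-p/2}.$$
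The last step uses $(1-2\xi)(d+p)=d+p/2$.

These norms sum to at most $2^{O(K)}$. Choose $b=2^{-C_4K}$ so that $b$ times their sum is at most $1/4$ for every labelling. Let $\nu$ have density
$$1-bh^\beta f(x/h).$$
It belongs to the class in Theorem 3. For uniform $\mu$,
$$\mathrm{OT}_p(\mu,\nu)=bh^{\beta+d+p}\|f\|_* .$$
By (6) and (7), the values of this functional under the two hypotheses are separated by at least
$$2^{-O(K)}h^{\beta+p}.\tag{14}$$

### Indistinguishability

A Poisson process with intensity $2n\nu$ is the superposition of two independent processes, with intensities
$$2n\Big(\tfrac12-bh^\beta f_0(x/h)\Big)\qquad\text{and}\qquad2n\Big(\tfrac12-bh^\beta\sum_{j\ge1}f_j(x/h)\Big).$$
Both intensities are at least $n/2$. Revealing the two processes separately can only increase total variation.

The second process does not depend on the labelling. The first depends on it only inside the disjoint balls of radius $h/4$ around the rescaled leaf terminals. Its restriction to the balls of one leaf has a law that depends, up to translation, only on that leaf's state. So the setting of Lemma 7 applies.

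The Kullback–Leibler divergence between Poisson processes with intensities $u$ and $u'$ is at most $\int(u-u')^2/u'$. We have $\|f_0\|_\infty\le2^{O(K)}$ and $|X_0|\le2^{O(K)}$. Pinsker's inequality therefore gives
$$\mathrm{tv}_0^2\le2^{O(K)}\,nh^{2\beta+d}.$$

Choose
$$N=\Big\lceil\frac{(2^{C_5K}n)^{1/(2\beta+d)}}{3\rho}\Big\rceil,$$
with $C_5$ large enough that $\mathrm{tv}_0\le2^{-C_0K}$. Since $\rho=n^{o(1)}$, for large $n$ we have $h\ge2^{-O(K)}n^{-1/(2\beta+d)}$ and $N^d\le n^2$. By Lemma 7, the two mixtures are at total variation distance at most $n^22^{-(\log n)^{12}}=o(1)$.

Le Cam's argument and (14) bound the risk below by $2^{-O(K)}n^{-(\beta+p)/(2\beta+d)}$. Since $K=O((\log^*n)^2)$, Theorem 3 follows. ∎

## References

1. T. Liang, *Estimating certain integral probability metric (IPM) is as hard as estimating under the IPM*, arXiv:1911.00730. Earlier version: *On the minimax optimality of estimating the Wasserstein metric*, arXiv:1908.10324.
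2. J. Niles-Weed and P. Rigollet, *Estimation of Wasserstein distances in the spiked transport model*, Bernoulli 28 (2022), 2663–2688.
3. T. Manole and J. Niles-Weed, *Sharp convergence rates for empirical optimal transport with smooth costs*, Ann. Appl. Probab. 34 (2024); arXiv:2106.13181.
4. K. Kato and B. Wang, *Minimax rates for estimating optimal transport distances with vanishing separation*, arXiv:2611.37713.
5. N. Fournier and A. Guillin, *On the rate of convergence in Wasserstein distance of the empirical measure*, Probab. Theory Related Fields 162 (2015).
6. L. Chizat, P. Roussillon, F. Léger, F.-X. Vialard and G. Peyré, *Faster Wasserstein distance estimation with the Sinkhorn divergence*, NeurIPS 2020.
7. S. Hundrieser, T. Staudt and A. Munk, *Empirical optimal transport between different measures adapts to lower complexity*, Ann. Inst. Henri Poincaré Probab. Stat. 60 (2024); arXiv:2202.10434.
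8. G. Valiant and P. Valiant, *The power of linear estimators*, FOCS 2011.
9. J. Jiao, Y. Han and T. Weissman, *Minimax estimation of the $L_1$ distance*, IEEE Trans. Inform. Theory 64 (2018).
10. A. Shamir, *How to share a secret*, Comm. ACM 22 (1979).
11. G. Godefroy and N. J. Kalton, *Lipschitz-free Banach spaces*, Studia Math. 159 (2003).
12. H. M. Wagner, *On a class of capacitated transportation problems*, Management Science 5 (1959).
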